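# Hoffman-type bases and enriched monomial bases for finite multiple zeta values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Evaluating a quasisymmetric function at $1,\frac12,\dots,\frac1{p-1}$ modulo all large primes $p$ gives a finite multiple zeta value. We prove that these values are spanned by the values of the monomial functions $M_{(1,2,a_1,\dots,a_m)}$ with all $a_i\in\{2,3\}$, and that the motivic lifts of the latter form a basis. This is the analogue modulo primes of Brown's theorem on Hoffman's conjecture. It proves the spanning half of a conjecture of Zhao, and the whole of its motivic form.

For alternating sums, we obtain a spanning family, again motivically a basis, from the enriched $q$-monomial functions indexed by odd compositions, for every rational $q\ne-1$. The case $q=1$ identifies Stembridge's peak algebra, as a graded vector space, with the motivic Euler sums modulo $2\pi i$.

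## 1. Introduction

The substitution $x_i=1/i$ turns the convergent monomial quasisymmetric functions $M_\alpha$ into multiple zeta values. This substitution has a large kernel, and a basic problem is to find functions whose values form a basis. Hoffman [Hof97] conjectured that the compositions with entries $2$ and $3$ give one. Brown [Bro12] proved this for motivic multiple zeta values, and thereby showed that Hoffman's values span.

Hoffman [Hof15] and Zhao also studied the truncated substitution
$$x_i=1/i\quad(i<p),\qquad x_i=0\quad(i\ge p)$$
modulo primes $p$. The resulting *finite multiple zeta values* $\zeta_{\mathcal A}(f)$, for $f\in\operatorname{QSym}$, are the subject of the Kaneko–Zagier conjecture (see [Kan19]). Define $d_n$ by $\sum d_nt^n=(1-t^2-t^3)^{-1}$. Work of Akagi–Hirose–Yasuda, Jarossay and Chatzistamatiou shows that the space $\mathcal Z_n$ of finite multiple zeta values of weight $n$ has dimension at most $d_{n-3}$, and equality is expected.

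That argument does not say which values span. On numerical evidence, Zhao [Zha15] conjectured that the compositions in the first of the following two sets give a basis:
$$\mathcal B_n=\{(1,2,a_1,\dots,a_m)\},\qquad \mathcal C_n=\{(1,a_1,\dots,a_m,2)\}.$$
Here $m\ge0$, all $a_i$ lie in $\{2,3\}$, and the total size is $n$. Both sets have $d_{n-3}$ elements. We write $E_\alpha$ for Hoffman's essential quasisymmetric functions.

**Theorem 1.1.** *Let $n\geq1$. The map $\zeta_{\mathcal A}$ sends each of the four families*
$$(M_\alpha)_{\alpha\in\mathcal B_n},\qquad (M_\alpha)_{\alpha\in\mathcal C_n},\qquad (E_\alpha)_{\alpha\in\mathcal B_n},\qquad (E_\alpha)_{\alpha\in\mathcal C_n}$$
*to a spanning family of $\mathcal Z_n$.*

Grinberg and Vassilieva [GV] interpolate between $M_\alpha$, $E_\alpha$ and Hsiao's monomial peak functions by a family $\eta^{(q)}_\alpha$. Their introduction points to multiple zeta values through the block shuffle product of Hirose and Sato [HS22]. Our second result shows that their functions span the *finite Euler sums*, in which signs are allowed. Let $\zeta^-_{\mathcal A}$ be the evaluation that carries the sign $(-1)^i$, where $i$ is the largest summation index. Let $\operatorname{Odd}_n$ be the set of compositions of $n$ with odd entries.

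**Theorem 1.2.** *Let $n\ge1$ and $q\in\mathbb Q\setminus\{-1\}$. The values $\zeta^-_{\mathcal A}(\eta^{(q)}_\alpha)$ with $\alpha\in\operatorname{Odd}_n$ span the finite Euler sums of weight $n$.*

Both theorems come from a motivic statement. Let $\mathcal U$ be the algebra of motivic Euler sums modulo $2\pi i$, and let $\mathcal U'$ be its subalgebra of motivic multiple zeta values. The finite values have standard lifts $\zeta_S$ and $\zeta_S^-$ to $\mathcal U$, recalled in Section 3.

**Theorem 1.3.** *Let $n\geq1$.*

**(a)** *Each of the families $(\zeta_S(\alpha))_{\alpha\in\mathcal B_n}$ and $(\zeta_S(\alpha))_{\alpha\in\mathcal C_n}$ is a basis of $\mathcal U'_n$.*

**(b)** *For each $q\in\mathbb Q\setminus\{-1\}$, the family $(\zeta_S^-(\eta^{(q)}_\alpha))_{\alpha\in\operatorname{Odd}_n}$ is a basis of $\mathcal U_n$. In particular, $\zeta_S^-$ maps the degree-$n$ part of the peak algebra bijectively onto $\mathcal U_n$.*

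We do not prove that the finite values themselves are linearly independent. By Theorem 1.3, this is equivalent to the conjectural injectivity of the finite period map in weight $n$. The real analogue is likewise open for Hoffman's values.

The closest earlier result is Yasuda's theorem [Yas16] that the real symmetric values, taken all together, span the multiple zeta values modulo $\pi^2$. To our knowledge, no explicit spanning family of size $d_{n-3}$ has been established for $\mathcal Z_n$.

Our strategy, a filtration followed by a $2$-adic determinant, is that of Deligne [Del10] and Brown [Bro12]. Part (b) is close to Deligne's argument. Part (a) uses Zagier's evaluation [Zag12], Charlton's block decomposition [Cha21], and a polynomial encoding of blocks due to Keilthy [Kei22]. For Zhao's set $\mathcal B_n$, the natural matrix is in general singular modulo $2$. The additional step is a rescaling according to the number of final $3$'s, which makes it invertible.

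### 1.1. Structure of the paper

Section 2 fixes notation. Section 3 states the results that we quote and reduces Theorem 1.3 to a computation with words. We prove part (b) in Section 4. Section 5 translates the computation for part (a) into the language of blocks, and Section 6 completes it. Section 7 treats the essential functions and gives further applications.

## 2. Quasisymmetric functions and harmonic sums

### 2.1. Compositions and bases

We work over $\mathbb Q$. A composition $\alpha=(\alpha_1,\dots,\alpha_\ell)$ has size $|\alpha|$, length $\ell(\alpha)$ and reversal $\operatorname{rev}\alpha$. Its set of proper partial sums is $D(\alpha)$. Its complement $\overline\alpha$ is the composition of the same size with the complementary set of partial sums. The symbol $\{2\}^m$ stands for $m$ consecutive entries $2$.

**Definition 2.1.** We set
$$M_\alpha=\sum_{i_1<\dots<i_\ell}x_{i_1}^{\alpha_1}\cdots x_{i_\ell}^{\alpha_\ell},\qquad
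\eta^{(q)}_\alpha=\sum_{\substack{|\beta|=|\alpha|\\ D(\beta)\subseteq D(\alpha)}}(q+1)^{\ell(\beta)}M_\beta,\qquad E_\alpha=\eta^{(0)}_\alpha .$$

The functions $\eta^{(1)}_\alpha$ with $\alpha$ odd form a basis of the peak algebra (Hsiao; see [GV]). Comparing the usual formula for the antipode of $M_\alpha$ with Takeuchi's formula gives
$$(-1)^{\ell(\alpha)}E_{\operatorname{rev}\alpha}=\sum_{\alpha=\beta_1\cdots\beta_j}(-1)^jM_{\beta_1}\cdots M_{\beta_j}.\tag{1}$$
The sum runs over all ways to cut $\alpha$ into nonempty consecutive pieces.

### 2.2. Finite values

**Definition 2.2.** Let $\mathcal A=\prod_p\mathbb F_p\big/\bigoplus_p\mathbb F_p$, which is a $\mathbb Q$-algebra. For $\varepsilon\in\{\pm1\}^\ell$, the *finite Euler sum* of weight $|\alpha|$ is
$$\zeta_{\mathcal A}(\alpha;\varepsilon)=\Bigl(\ \sum_{0<i_1<\dots<i_\ell<p}\frac{\varepsilon_1^{i_1}\cdots\varepsilon_\ell^{i_\ell}}{i_1^{\alpha_1}\cdots i_\ell^{\alpha_\ell}}\bmod p\Bigr)_p\in\mathcal A .$$
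We omit $\varepsilon$ when all signs are $1$. The space $\mathcal Z_n$ is spanned by the $\zeta_{\mathcal A}(\alpha)$ with $|\alpha|=n$. We define linear maps by
$$\zeta_{\mathcal A}(M_\alpha)=\zeta_{\mathcal A}(\alpha),\qquad \zeta^-_{\mathcal A}(M_\alpha)=\zeta_{\mathcal A}(\alpha;1,\dots,1,-1).$$

The map $\zeta_{\mathcal A}$ is an algebra homomorphism. The substitution $i\mapsto p-i$ gives
$$\zeta_{\mathcal A}(M_{\operatorname{rev}\alpha})=(-1)^{|\alpha|}\zeta_{\mathcal A}(M_\alpha),\qquad \zeta_{\mathcal A}(E_{\operatorname{rev}\alpha})=(-1)^{|\alpha|}\zeta_{\mathcal A}(E_\alpha).\tag{2}$$
Thus Theorem 1.1 does not depend on the convention for the order of summation.

## 3. Motivic Euler sums

### 3.1. Iterated integrals

We identify a word $w$ in the letters $0,1,-1$ with a monomial in noncommuting variables $e_0,e_1,e_{-1}$. For $a,b\in\{0,\pm1\}$, let $I(a;w;b)$ be the motivic version, modulo $2\pi i$, of the regularized iterated integral from $a$ to $b$ of the forms $dt/(t-w_j)$.

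These elements generate the algebra $\mathcal U$, graded by the length of $w$. Those in which $-1$ does not occur generate $\mathcal U'$. We put
$$\zeta(\alpha;\varepsilon)=(-1)^\ell\, I(0;\ \xi_10^{\alpha_1-1}\cdots\xi_\ell0^{\alpha_\ell-1};\ 1),\qquad \xi_j=\varepsilon_j\cdots\varepsilon_\ell,$$
and $\log2=I(0;-1;1)$.

We use the following known facts; see [DG05], [Gon05], [Bro12] and [Gla16].

**(F1)** We have $\dim\mathcal U_n\le|\operatorname{Odd}_n|$. The dimension of $\mathcal U'_n$ is at most the number of compositions of $n$ into odd parts $\ge3$.

**(F2)** The series $\Phi_{a,b}=\sum_wI(a;w;b)\,w$ satisfy the shuffle relations, as well as $\Phi_{a,a}=1$ and $\Phi_{a,b}\Phi_{b,c}=\Phi_{a,c}$. Moreover,
$$I(a;w;b)=(-1)^{|w|}I(b;\operatorname{rev}w;a),\qquad I(0;0;1)=I(0;1;1)=0.$$
An integral is unchanged when all its entries are negated. If $-1$ does not occur, it is also unchanged when $0$ and $1$ are exchanged.

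**(F3)** (Goncharov's coproduct.) Let $\lambda$ be a linear form on $\mathcal U_d$ that vanishes on products of elements of positive weight. Then $\mathcal U$ has a derivation $\partial_\lambda$ with
$$\partial_\lambda I(a_0;a_1\cdots a_n;a_{n+1})=\sum_{i=0}^{n-d}\lambda\bigl(I(a_i;a_{i+1}\cdots a_{i+d};a_{i+d+1})\bigr)\,I(a_0;a_1\cdots a_i\,a_{i+d+1}\cdots a_n;a_{n+1}).$$

**(F4)** Neither $\log 2$ nor any $\zeta(2k+1)$ with $k\ge1$ is a linear combination of such products. For $k\ge1$, we have $\zeta(2k+1;-1)=(4^{-k}-1)\zeta(2k+1)$.

**(F5)** (Zagier [Zag12]; Brown [Bro12, Lemma 3.8 and Theorem 4.3].) For $a,b\ge0$ and $k=a+b+1$, we have
$$I(0;(10)^a100(10)^b;1)=2\left[\binom{2k}{2a+2}-(1-4^{-k})\binom{2k}{2b+1}\right]\zeta(2k+1).$$
Also, $I(0;0(10)^k;1)=2\zeta(2k+1)$ for $k\ge1$.

### 3.2. The finite period map

**Definition 3.1.** The *symmetric value* of $(\alpha;\varepsilon)$ is
$$\zeta_S(\alpha;\varepsilon)=\sum_{i=0}^{\ell}\Bigl(\prod_{j>i}(-1)^{\alpha_j}\varepsilon_j\Bigr)\,\zeta(\alpha_1,\dots,\alpha_i;\varepsilon_1,\dots,\varepsilon_i)\,\zeta(\alpha_\ell,\dots,\alpha_{i+1};\varepsilon_\ell,\dots,\varepsilon_{i+1}).$$
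We define $\zeta_S(\alpha)\in\mathcal U'$ and the linear map $\zeta_S^-$ as in Definition 2.2.

The last fact that we quote connects these elements with sums modulo primes.

**(F6)** There is an algebra homomorphism $\operatorname{per}:\mathcal U\to\mathcal A$ such that $\operatorname{per}\zeta_S(\alpha;\varepsilon)=\zeta_{\mathcal A}(\alpha;\varepsilon)$.

This map reduces suitably normalized $p$-adic periods modulo $p$. It is well defined by Chatzistamatiou's integrality theorem [Chz17]. The stated identity is the leading term of Jarossay's formula for multiple harmonic sums [Jar]. For $\mathcal U'$, the result is also due to Akagi, Hirose and Yasuda; see [Ros19] and [Kan19].

Applying $\operatorname{per}$ to Theorem 1.3 gives Theorem 1.2 and the first two families of Theorem 1.1.

### 3.3. A pairing with words

**Convention 3.2.** For each $k\ge0$, we choose a linear form $\lambda_k$ on $\mathcal U_{2k+1}$ that vanishes on products. We require it to be nonzero on $\log2$ if $k=0$, and on $\zeta(2k+1)$ if $k\geq1$. This is possible by (F4). We shall scale these forms differently in Sections 4 and 5.

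Write $\partial_k=\partial_{\lambda_k}$. A sequence $\mathbf k=(k_1,\dots,k_s)$ has *weight* $\sum(2k_i+1)$. For $f\in\mathcal U$ of the same weight, set
$$\langle\mathbf k,f\rangle=\partial_{k_1}\cdots\partial_{k_s}f\in\mathbb Q.$$
For $f$ of any other weight, set $\langle\mathbf k,f\rangle=0$.

Define
$$\sigma_{k,a}=\sum_{|w|=2k+1}\lambda_k(I(0;w;a))\,w .$$
This is a Lie polynomial by the shuffle relations, and $\sigma_{k,0}=0$. Since $\Phi_{0,a}\Phi_{a,b}=\Phi_{0,b}$, we have
$$\sum_{|w|=2k+1}\lambda_k(I(a;w;b))\,w=\sigma_{k,b}-\sigma_{k,a}.\tag{3}$$
Let $\theta_k$ be the derivation of $\mathbb Q\langle e_0,e_1,e_{-1}\rangle$ given by $\theta_k(e_a)=[\sigma_{k,a},e_a]$. With $a_0=a_{n+1}=0$, we can write
$$\theta_k(a_1\cdots a_n)=\sum_{i=0}^na_1\cdots a_i\,(\sigma_{k,a_{i+1}}-\sigma_{k,a_i})\,a_{i+1}\cdots a_n.\tag{4}$$

**Proposition 3.3.** *Put $w(\alpha;\varepsilon)=\xi_10^{\alpha_1-1}\cdots\xi_\ell0^{\alpha_\ell-1}\,1$, where $\xi_j=\varepsilon_j\cdots\varepsilon_\ell$. Then $(-1)^\ell\langle\mathbf k,\zeta_S(\alpha;\varepsilon)\rangle$ is the coefficient of $w(\alpha;\varepsilon)$ in*
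$$\theta_{k_s}\cdots\theta_{k_1}(e_1-e_{-1}).$$

*Proof.* Set
$$G=\sum_{\xi=\pm1}\xi\;\Phi_{0,\xi}\,e_\xi\,\Phi_{0,\xi}^{-1}.$$

*Claim 1: The coefficient of $w(\alpha;\varepsilon)$ in $G$ is $(-1)^\ell\zeta_S(\alpha;\varepsilon)$.*

Put $\xi_{\ell+1}=1$. Splitting the word as $u\,\xi_{i+1}\,v$, where $0\le i\le\ell$, contributes
$$\xi_{i+1}\,I(0;u;\xi_{i+1})\,I(\xi_{i+1};v;0).$$
By (F2), the first integral is $(-1)^i\zeta(\alpha_1,\dots,\alpha_i;\varepsilon_1,\dots,\varepsilon_i)$. The second is $(-1)^{|v|+\ell-i}\zeta(\alpha_\ell,\dots,\alpha_{i+1};\varepsilon_\ell,\dots,\varepsilon_{i+1})$. Since $|v|=\sum_{j>i}\alpha_j$ and $\xi_{i+1}=\prod_{j>i}\varepsilon_j$, Claim 1 follows.

*Claim 2: We have $\partial_kG=\theta_kG$, where $\partial_k$ acts on coefficients and $\theta_k$ on words.*

Write $\Phi=\Phi_{0,\xi}$ and $\sigma=\sigma_{k,\xi}$. By (F3), (3) and (4), we have $\partial_k\Phi=\theta_k\Phi+\Phi\sigma$. The extra term arises because the right endpoint is $\xi$ rather than $0$. Thus the derivation $\partial_k-\theta_k$ acts by
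$$\Phi\mapsto\Phi\sigma,\qquad \Phi^{-1}\mapsto-\sigma\Phi^{-1},\qquad e_\xi\mapsto-[\sigma,e_\xi].$$
It therefore annihilates $\Phi e_\xi\Phi^{-1}$, which proves Claim 2.

The $\partial$'s commute with the $\theta$'s, so
$$\partial_{k_1}\cdots\partial_{k_s}G=\theta_{k_s}\cdots\theta_{k_1}G.$$
Suppose that $\mathbf k$ has weight $|\alpha|$, and take the coefficient of $w(\alpha;\varepsilon)$. This word has length $|\alpha|+1$, so only the length-one part $e_1-e_{-1}$ of $G$ contributes on the right. For any other weight, both quantities in the proposition vanish. $\square$

## 4. The enriched basis of Euler sums

In this section, we take $\lambda_0(\log2)=1$ and $\lambda_k(\zeta(2k+1))=4^k$ for $k\ge1$. The *depth* of a word is its number of nonzero letters. We write $\operatorname{ad}=\operatorname{ad}e_0$.

**Lemma 4.1.** *For $\xi=\pm1$, we have*
$$\sigma_{k,\xi}=a_k\operatorname{ad}^{2k}e_\xi+b_k\operatorname{ad}^{2k}e_{-\xi}+(\text{words of depth}\ge2),$$
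*where $a_k$ is an even integer and $b_k$ is an odd integer.*

*Proof.* The Lie polynomial $\sigma_{k,\xi}$ has no term of depth $0$, since $I(0;0;\xi)=0$. Its part of depth $1$ necessarily has the stated shape. The coefficients of $e_{\pm\xi}e_0^{2k}$ are given by (F2) and (F4). They are $(a_0,b_0)=(0,1)$, and $(a_k,b_k)=(-4^k,4^k-1)$ for $k\ge1$. $\square$

*Proof of Theorem 1.3 (b).* Consider the square matrix
$$\bigl(\langle\mathbf k,\zeta_S^-(\eta^{(q)}_\alpha)\rangle\bigr),$$
where $\mathbf k$ ranges over sequences of nonnegative integers of weight $n$ and $\alpha$ ranges over $\operatorname{Odd}_n$. By (F1), it suffices to prove that this matrix is invertible.

Each $\theta_k$ raises depth by at least $1$. By Proposition 3.3, we therefore have $\langle\mathbf k,\zeta_S^-(M_\beta)\rangle=0$ whenever the length $s$ of $\mathbf k$ exceeds $\ell(\beta)$. So the matrix is block triangular. In the diagonal block $s=\ell(\alpha)$, only the term $(q+1)^sM_\alpha$ of $\eta^{(q)}_\alpha$ contributes.

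We must thus study the coefficients of the words
$$e_{-1}e_0^{\alpha_1-1}\cdots e_{-1}e_0^{\alpha_s-1}e_1\tag{5}$$
in $\theta_{k_s}\cdots\theta_{k_1}(e_1-e_{-1})$. For this we need only the depth-one parts of the $\sigma_{k,\xi}$.

The map $\theta_k$ only inserts letters, and it inserts them next to a nonzero letter. Hence we may discard, at every stage:

- any word that begins or ends with $0$;
- any word in which a letter $1$ is followed, anywhere later, by another nonzero letter.

With these omissions, Lemma 4.1 gives
$$\theta_k(e_1-e_{-1})=2b_k\,e_{-1}e_0^{2k}e_1.$$

We divide by $2$ and compute the remaining steps modulo $2$. Each nonzero letter can now only insert the opposite letter. The sole surviving insertion places $\operatorname{ad}^{2k}e_{-1}$ just before the final $e_1$.

Encode $e_{-1}e_0^{i_1}\cdots e_{-1}e_0^{i_j}e_1$ as $y_1^{i_1}\cdots y_j^{i_j}$. This insertion is then multiplication by $(y_j-y_{j+1})^{2k}$. Putting $Y_j=y_j^2$, we obtain modulo $2$ the polynomial
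$$Y_1^{k_1}(Y_1+Y_2)^{k_2}\cdots(Y_{s-1}+Y_s)^{k_s}.$$

As $\mathbf k$ varies, these are the monomials of degree $(n-s)/2$ in a basis of linear forms. They therefore form a basis of the polynomials of that degree in $\mathbb F_2[Y_1,\dots,Y_s]$. The words (5) with $\alpha$ odd encode exactly the monomials of that degree in $Y_1,\dots,Y_s$. Hence every diagonal block is invertible. $\square$

## 5. The block action

From now on, all words use only the letters $0$ and $1$, and all $k_i$ are positive. The ideal generated by $e_{-1}$ is stable under $\theta_k$, so we may set $e_{-1}=0$ in Proposition 3.3. We write $w(\alpha)$ for the word attached to $\alpha$. We rescale $\lambda_k$ so that
$$\lambda_k(\zeta(2k+1))=-\frac1{4k(1-4^{-k})}.$$

### 5.1. Block codes

**Definition 5.1.** Let $w$ be a word. Cut the sequence $0w0$ between any two equal adjacent letters. The pieces are its *blocks*. If their lengths are $j_0+1,\dots,j_s+1$, then $w$ has *block degree* $s$ and *code*
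$$z_{j_0}\cdots z_{j_s}\in\mathbb Q\langle z_0,z_1,\dots\rangle.$$
A word is determined by its code. We abbreviate
$$v_m=z_{2m}\quad(m\ge1),\qquad h_m=z_1z_{2m+1}\quad(m\ge0).$$

**Example 5.2.** The word $1$ has code $v_1$. Reading off the blocks gives the following codes of $w(\alpha)$:
$$\begin{aligned}
\alpha=(1,\{2\}^{m_1},3,\{2\}^{m_2},\dots,3,\{2\}^{m_s})&:\quad h_{m_1}v_{m_2+1}\cdots v_{m_s+1},\\
\alpha=(\{2\}^{m_0},3,\{2\}^{m_1},\dots,3,\{2\}^{m_s})&:\quad v_{m_0+1}v_{m_1+1}\cdots v_{m_s+1}.
\end{aligned}$$
Both have block degree $s$. In the first line, $\alpha\in\mathcal B_n$ means $m_1\ge1$, and $\alpha\in\mathcal C_n$ means $m_s\ge1$.

Let $P_k$ and $Q_k$ be the parts of $(x+y)^{2k}$ that are even and odd in $x$, respectively. Set
$$\rho_k=\frac{Q_k}{2k}+\frac{P_k}{2k(1-4^{-k})}.$$
Let $\Delta_k$ be the derivation of $\mathbb Q\langle z_0,z_1,\dots\rangle$ given by
$$\Delta_kz_j=\rho_k(x,y)\,(x^j-y^j),$$
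where a monomial $x^ay^b$ stands for $z_az_b$.

**Proposition 5.3.** *If $w$ has block degree $s$, then all words in $\theta_kw$ have block degree at least $s+1$. The part of block degree $s+1$ is obtained by applying $\Delta_k$ to the code of $w$.*

*Proof.* By (3) and (4), $\theta_k$ inserts a word $u$ of length $2k+1$ between adjacent letters $a\ne b$ of $0w0$. The coefficient of this insertion is $\lambda_k(I(a;u;b))$.

The sequence $aub$ has an even number of adjacent pairs. Since $a\ne b$, an odd number of these are unequal. Hence an odd number are equal, which proves the first claim.

Suppose that exactly one pair is equal, so that $aub$ has two blocks, of lengths $i$ and $i'$. Each pair of positive integers with $i+i'=2k+3$ occurs for exactly one $u$. By (F2), we have $I(a;u;b)=c(i,i')$ for an element $c(i,i')$ that depends only on the two lengths, and $c(i',i)=-c(i,i')$.

Put $\gamma=1-4^{-k}$. Fact (F5) gives all the values with $i$ odd:
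$$\sum_{i\text{ odd}}c(i,i')\,x^{i-1}y^{i'-1}=2\,(yP_k-\gamma xQ_k)\,\zeta(2k+1).$$
Antisymmetrizing in $x$ and $y$ gives $-2(x-y)(P_k+\gamma Q_k)\,\zeta(2k+1)$. Applying $\lambda_k$, we obtain
$$\sum_{i,i'}\lambda_k(c(i,i'))\,x^{i-1}y^{i'-1}=(x-y)\rho_k.$$

Now insert into the $g$-th gap of a block of length $j+1$, where $1\le g\le j$. The two new blocks have lengths $g-1+i$ and $j-g+i'$. So the generating polynomial above is multiplied by $x^{g-1}y^{j-g}$. Summing over $g$ gives $\rho_k\,(x^j-y^j)$. $\square$

### 5.2. Discarding irrelevant codes

Write $X=x^2$ and $Y=y^2$, and decompose $\rho_k=xy\,A_k(X,Y)+B_k(X,Y)$. Let $\mathbb Z_{(2)}$ be the ring of rational numbers with odd denominator. All congruences below are taken over this ring.

**Lemma 5.4.** *The polynomials $A_k$ and $B_k$ have coefficients in $\mathbb Z_{(2)}$. Moreover,*
$$A_k(0,Y)=Y^{k-1},\qquad A_k\equiv(X+Y)^{k-1}\pmod2,$$
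$$B_1=\tfrac23(X+Y),\qquad B_k\equiv0\pmod 4\quad(k\ge2).$$

*Proof.* We have
$$A_k=\sum_{b=0}^{k-1}\frac1{2b+1}\binom{2k-1}{2b}X^bY^{k-1-b},\qquad B_k=\frac{4^k}{2k(4^k-1)}P_k.$$
Lucas's theorem gives $\binom{2k-1}{2b}\equiv\binom{k-1}b\pmod 2$. For $k\ge2$, the number $4^k/(2k)$ lies in $4\mathbb Z_{(2)}$. $\square$

**Definition 5.5.** A code is *good* if it is a nonempty product of $v$'s, or an $h_m$ followed by a possibly empty product of $v$'s.

**Lemma 5.6.** *To compute the coefficients of good codes in $\Delta_{k_s}\cdots\Delta_{k_1}v_1$, we may discard all other codes at every stage. On good codes, $\Delta_k$ then acts as the sum of the following substitutions, each applied to one factor:*

- **(i)** *any $v_m$ is replaced by $B_k\,(X^m-Y^m)$, where $X^aY^b$ means $v_av_b$;*
- **(ii)** *an initial $v_m$ is replaced by $-h_{m+k-1}$;*
- **(iii)** *$h_m$ is replaced by $B_kX^m-A_kY^{m+1}$, where $X^aY^b$ means $h_av_b$.*

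*Terms that would contain a factor $v_0$ are omitted. The codes $h_0v_1^t$ never occur.*

*Proof.* Call $z_j$ even or odd according to the parity of $j$. The map $\Delta_k$ replaces an even letter by two letters of equal parity. It replaces an odd letter by one even and one odd letter. So every code that occurs has an even number of odd letters.

If such a code is not good, it has one of the following defects:

1. It contains $z_0$.
2. It has at least four odd letters.
3. It has two odd letters, with an even letter somewhere to the left of the second.
4. Its only two odd letters come first, but the first is not $z_1$.

Defect 1 persists because $\Delta_kz_0=0$. Defect 2 persists because the number of odd letters cannot decrease. Defect 3 persists or turns into defect 2. Defect 4 persists or turns into defect 2 or 3. This proves the first assertion.

Rule (i) is the even–even part of $\rho_k\,(x^{2m}-y^{2m})$. The odd–odd part yields a good code only when the letter is initial and the exponent of $x$ is $1$. Since $A_k(0,Y)=Y^{k-1}$, this gives (ii). In $h_m$, only the second letter may be split, and only into an odd letter followed by an even one. This gives (iii).

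Finally, after $s$ steps the indices of the $z$'s add up to $2+2\sum k_i\ge2s+2$. The code $h_0v_1^{s-1}$ has the right number of letters, but its indices add up to $2s$. $\square$

## 6. The Hoffman-type bases

### 6.1. Rescaling by the final $3$'s

We now treat $h_m$ as a single factor.

**Definition 6.1.** Write a good code as $c=c'v_1^t$, with $c'$ nonempty and $t$ as large as possible. Set $t(c)=t$, and call the last factor of $c'$ the *pivot*. Let $\Lambda$ be the $\mathbb Z_{(2)}$-span of the elements $2^{t(c)}c$, where $c$ ranges over the good codes other than the $h_0v_1^t$.

For $\alpha$ as in the first line of Example 5.2, we write $t(\alpha)$ for the value of $t$ on its code. This is the number of consecutive $3$'s at the end of $\alpha$.

To describe $\Lambda/2\Lambda$, introduce the $\mathbb F_2$-vector space
$$\mathcal M=\bigoplus_{j\ge1}X_j\,\mathbb F_2[X_1,\dots,X_j].$$
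We identify the part of $\Lambda/2\Lambda$ spanned by codes beginning with an $h$ with $\mathcal M[T]$, by
$$2^t\,h_{m_1}v_{m_2+1}\cdots v_{m_j+1}\,v_1^t\ \longleftrightarrow\ T^tX_1^{m_1}\cdots X_j^{m_j}\qquad(m_j\ge1).$$
For $k\geq1$, define a $T$-linear operator $R_k$ from the $j$-th summand to the $(j+1)$-st by
$$R_kf=(X_1+X_2)^{k-1}f(X_2,\dots,X_{j+1}).$$

**Proposition 6.2.** *The lattice $\Lambda$ is stable under all $\Delta_k$. Modulo $2\Lambda$, we have $\Delta_kv_1=X_1^k$. On $\mathcal M[T]$, the induced operators are*
$$\Delta_1=R_1+T,\qquad \Delta_k=R_k\quad(k\ge2).$$

*Proof.* Consider a term $\mu\,\tilde c$ of $\Delta_kc$. In the basis of $\Lambda$, its coefficient becomes $2^{t(c)-t(\tilde c)}\mu$. We examine the three kinds of terms in Lemma 5.6.

*Terms from (ii).* These do not change $t$, and have coefficient $-1$.

*Terms involving $A_k$.* These do not change $t$ either. This is clear when $h_m$ is not the pivot. When it is the pivot, we have $m\ge1$. The new factor $v_b$ then has $b\ge m+1\ge2$ and becomes the pivot. By Lemma 5.4, these terms induce $R_k$ modulo $2\Lambda$.

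*Terms involving $B_k$.* There are three cases.

- Splitting a factor to the left of the pivot does not change $t$.
- Splitting the pivot increases $t$ by at most $1$. This is clear if the pivot is the first factor. Otherwise the pivot is some $v_m$ with $m\ge2$, and it cannot become $v_1v_1$.
- Splitting one of the final $v_1$'s does not increase $t$. For $k\ge2$, it cannot become $v_1v_1$. For $k=1$, no term survives, because $(X+Y)(X-Y)$ has no mixed monomial.

Since $B_k$ is divisible by $2$, all these terms lie in $\Lambda$. They lie in $2\Lambda$ unless $k=1$ and $t$ increases.

For a code beginning with an $h$, exactly one such term remains. It is $\frac23X^mY$, which appends a $v_1$ to the pivot $h_m$ or $v_m$. Its rescaled coefficient is $\frac13$, so it induces multiplication by $T$.

For $c=v_1$ itself, the terms involving $B_k$ vanish if $k=1$ and lie in $2\Lambda$ if $k\ge2$. Thus $\Delta_kv_1\equiv h_k$, which corresponds to $X_1^k$. $\square$

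### 6.2. Proof of Theorem 1.3 (a)

*Proof.* Fix one of the sets $\mathcal B_n$ and $\mathcal C_n$. Consider the matrix
$$\bigl(\langle\mathbf k,\zeta_S(\alpha)\rangle\bigr),$$
where $\alpha$ ranges over this set and $\mathbf k$ over the sequences of positive integers of weight $n$.

The $\alpha$ of block degree $s$ and the $\mathbf k$ of length $s$ are equally numerous. Indeed, both correspond to the $s$-tuples of nonnegative integers with sum $(n-3s)/2$. By (F1), it suffices to show that this square matrix is invertible.

By Propositions 3.3 and 5.3, an entry vanishes if the length of $\mathbf k$ exceeds the block degree of $w(\alpha)$. In the $s$-th diagonal block, the entry is, up to the sign $(-1)^{\ell(\alpha)}$, the coefficient of the code of $w(\alpha)$ in $\Delta_{k_s}\cdots\Delta_{k_1}v_1$.

Divide the column of $\alpha$ by $2^{t(\alpha)}$. By Proposition 6.2, the entries now lie in $\mathbb Z_{(2)}$. Their residues modulo $2$ are coefficients of
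$$\Theta(\mathbf k)=\widetilde R_{k_s}\cdots\widetilde R_{k_2}X_1^{k_1}\in\mathcal M[T],$$
where $\widetilde R_1=R_1+T$ and $\widetilde R_k=R_k$ for $k\ge2$. We shall show that the rows of each diagonal block are independent modulo $2$.

*Claim 1: The elements $b_{\mathbf k}=R_{k_s}\cdots R_{k_2}X_1^{k_1}$ form a basis of $\mathcal M$.*

We have
$$b_{\mathbf k}=(X_1+X_2)^{k_s-1}\cdots(X_{s-1}+X_s)^{k_2-1}X_s^{k_1}.$$
The forms $X_1+X_2,\dots,X_{s-1}+X_s,X_s$ are a basis of the linear forms in $s$ variables. The $b_{\mathbf k}$ are exactly the monomials in them that are divisible by $X_s$. This proves Claim 1.

The columns for $\mathcal C_n$ are those with $t(\alpha)=0$. So they read the constant term of $\Theta(\mathbf k)$ with respect to $T$, which is $b_{\mathbf k}$. Claim 1 thus settles this case.

The columns for $\mathcal B_n$ read the monomials that are divisible by $X_1$. The other monomials span $(R_1\mathcal M)[T]$. Let
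$$\pi:\mathcal M[T]\to(\mathcal M/R_1\mathcal M)[T]$$
be the projection. It remains to prove the following.

*Claim 2: The elements $\pi\Theta(\mathbf k)$ are linearly independent over $\mathbb F_2$.*

Call $\mathbf k'$ *reduced* if it has length $1$ or its last entry is at least $2$. By Claim 1, the $\pi b_{\mathbf k'}$ with $\mathbf k'$ reduced form a basis of $\mathcal M/R_1\mathcal M$.

Every $\mathbf k$ consists, in exactly one way, of a reduced $\mathbf k'$ followed by $j\geq0$ entries $1$. Since $\pi R_1=0$, we obtain
$$\pi\Theta(\mathbf k)=\pi\bigl((R_1+T)^j\Theta(\mathbf k')\bigr)=T^j\,\pi\Theta(\mathbf k')=T^j\,\pi b_{\mathbf k'}+(\text{higher powers of }T).$$
The lowest terms $T^j\pi b_{\mathbf k'}$ are distinct basis elements. This proves Claim 2 and the theorem. $\square$

**Example 6.3.** Let $n=8$. The compositions $(1,2,2,3)$, $(1,2,3,2)$ and $(1,3,2,2)$ have codes $h_2v_1$, $h_1v_2$ and $h_0v_3$. Lemma 5.6 gives the following coefficients.

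| | $h_2v_1$ | $h_1v_2$ | $h_0v_3$ |
|---|---|---|---|
| $\Delta_2\Delta_1v_1$ | $-8/5$ | $11/15$ | $1$ |
| $\Delta_1\Delta_2v_1$ | $-2$ | $4/3$ | $1$ |

The first two columns belong to $\mathcal B_8$. They are dependent modulo $2$, but become independent once the first is divided by $2$. Expressing the third column through them yields
$$10\,\zeta_{\mathcal A}(1,3,2,2)+9\,\zeta_{\mathcal A}(1,2,2,3)+6\,\zeta_{\mathcal A}(1,2,3,2)=0.$$
For $p=11$, these three sums are $8$, $7$ and $0$, and indeed $80+63\equiv0\pmod{11}$.

## 7. Applications

### 7.1. The essential functions

We now finish the proof of Theorem 1.1. For a composition $\alpha$, define
$$f_\alpha=\sum_{\alpha=\beta_1\cdots\beta_j}(-1)^{j-1}\zeta_S(\beta_1)\cdots\zeta_S(\beta_j)\in\mathcal U'.$$
By (1), (2) and (F6), we have $\operatorname{per}f_\alpha=\pm\zeta_{\mathcal A}(E_\alpha)$. It therefore suffices to prove the following.

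**Proposition 7.1.** *The families $(f_\alpha)_{\alpha\in\mathcal B_n}$ and $(f_\alpha)_{\alpha\in\mathcal C_n}$ are bases of $\mathcal U'_n$.*

*Proof.* The $\partial_k$ are derivations. Hence $\langle\mathbf k,\zeta_S(\beta_1)\cdots\zeta_S(\beta_j)\rangle$ is a sum of products
$$\prod_i\langle\mathbf k^{(i)},\zeta_S(\beta_i)\rangle,$$
taken over all ways to distribute $\mathbf k$ into subsequences $\mathbf k^{(1)},\dots,\mathbf k^{(j)}$.

Let $s_i$ be the block degree of $w(\beta_i)$. By Example 5.2, the $s_i$ add up to the block degree of $w(\alpha)$. So the matrix $(\langle\mathbf k,f_\alpha\rangle)$ is again block triangular. In a diagonal block, a nonzero product requires each $\mathbf k^{(i)}$ to have length exactly $s_i$, with $s_i\geq1$.

The first factor of such a product is divisible by $2^{t(\beta_1)}$, by Proposition 6.2.

For $i\ge2$, the composition $\beta_i$ has $s_i$ entries $3$ and no entry $1$. Its code is a product of $v$'s, so only rule (i) of Lemma 5.6 contributes. The first step is applied to $v_1$, and is zero or divisible by $4$. Every later step is divisible by $2$. Thus the $i$-th factor is divisible by $2^{s_i+1}$.

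We have $t(\alpha)\le t(\beta_1)+s_2+\dots+s_j$. Therefore every product with $j\ge2$ is divisible by $2^{t(\alpha)+1}$. After rescaling, the diagonal blocks agree modulo $2$ with those of Section 6.2, and so are invertible. $\square$

**Corollary 7.2.** *The space $\mathcal Z_n$ is spanned by the values $\zeta_{\mathcal A}(E_\gamma)$, where $\gamma$ ranges over the compositions of $n$ of the form*
$$(\{2\}^{c_1},1,\{2\}^{c_2},1,\dots,\{2\}^{c_s},1)\qquad\text{with all }c_i\ge1.$$

*Proof.* Hoffman's duality [Hof15] states that $\zeta_{\mathcal A}(E_{\overline\alpha})=-\zeta_{\mathcal A}(E_\alpha)$. Let $\alpha\in\mathcal C_n$ be written as in Example 5.2. Its complement has the stated form, with $c_i=m_i+1$ for $i<s$ and $c_s=m_s$. Now apply Theorem 1.1. $\square$

### 7.2. Congruences modulo prime powers

Let $H_p(\alpha)=M_\alpha(1,\frac12,\dots,\frac1{p-1},0,0,\dots)$. We use the following refinement of (F6), taken from [Jar] and [Ros19].

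There are linear maps $\operatorname{per}_p:\mathcal U'\to\mathbb Q_p$ that send each fixed element into $\mathbb Z_p$ for all large $p$. There are also elements $\zeta_{S,j}(\alpha)\in\mathcal U'_{|\alpha|+j}$, with $\zeta_{S,0}=\zeta_S$, such that for every $N$ and all large $p$,
$$H_p(\alpha)\equiv\sum_{j<N}p^j\operatorname{per}_p\zeta_{S,j}(\alpha)\pmod{p^N}.$$

**Corollary 7.3.** *Let $\alpha$ be a composition of $n\geq1$, and let $N\ge1$. There are rational numbers $c_\beta$, independent of $p$, such that for all large $p$,*
$$H_p(\alpha)\equiv\sum_{j<N}p^j\sum_{\beta\in\mathcal B_{n+j}}c_\beta H_p(\beta)\pmod{p^N}.$$

*Proof.* In $\prod_m\mathcal U'_m$, set $\widehat\zeta(\beta)=\sum_j\zeta_{S,j}(\beta)$. By Theorem 1.3 (a), the lowest terms of the $\widehat\zeta(\beta)$ with $\beta\in\mathcal B_m$ form a basis of $\mathcal U'_m$.

We can therefore subtract from $\widehat\zeta(\alpha)$ a combination of these elements that removes its components of weights $n,\dots,n+N-1$, one after another. Applying $p^{m-n}\operatorname{per}_p$ to the component of weight $m$ gives the congruence. $\square$

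### 7.3. Real values and remaining questions

The real period map sends $\mathcal U'$ onto the algebra of multiple zeta values modulo $\pi^2$. Theorem 1.3 (a) thus sharpens Yasuda's theorem.

**Corollary 7.4.** *Modulo $\pi^2$, the multiple zeta values of weight $n$ are spanned by the $d_{n-3}$ real symmetric values indexed by $\mathcal B_n$.*

Moreover, every $\alpha$ of size $n$ has a single rational expansion in terms of $\mathcal B_n$ that is valid both for its finite value and for its real symmetric value. This is the expansion of $\zeta_S(\alpha)$ in the basis of Theorem 1.3 (a).

Other bases for finite Euler sums have been conjectured by Zhao [Zha15] and by Kaneko, Murakami and Yoshihara [KMY]. They differ from the family in Theorem 1.2, and we do not settle those conjectures here.
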